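\documentclass[11pt]{article}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\BM}{d_{\mathrm{BM}}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\iu}{\mathrm i}
\newcommand{\ls}{\leqslant}
\newcommand{\gr}{\geqslant}

\begin{document}
\small

\title{\bf Banach--Mazur distances between zonoids and between subspaces of $L_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\footnotesize
By a theorem of Lewis, two $n$ dimensional subspaces of $L_p$ are at Banach--Mazur distance at most $n^{|2/p-1|}$, and Gluskin's spaces show that this order is attained when $p\gr2$.
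It is proved that for every $1\ls p<2$ the largest distance is smaller than Lewis's bound by a power of $n$.
In particular, any two zonoids in $\R^n$ are at distance at most $Cn^{2/3}$.
The case $p=1$ follows from the inequality
$$ \BM(X,Y)\ls C\bigl(n\,c_1(X)\bigr)^{2/3}, $$
valid for all $n$ dimensional normed spaces $X$ and $Y$, where $c_1(X)$ is the least distortion of a linear embedding of $X$ into $L_1$.
Neither exponent in this inequality can be lowered.
It shows that the largest distance between a zonoid and a symmetric convex body is $n^{2/3}$ up to a logarithmic factor.
Its proof combines the determinant method of Friedland, Naor and Youssef with a second extremal problem, which adapts the Euclidean structure of the domain to the operator.
For $p>1$ the operator is a Gaussian matrix with a block covariance structure, and its small singular directions are controlled by a resolvent estimate.
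\end{abstract}

\section{Introduction}

John's theorem implies that two $n$ dimensional normed spaces are at Banach--Mazur distance at most $n$.
Gluskin~\cite{Gluskin81} constructed pairs for which this order is attained, so that nothing is lost by passing through the Euclidean space.
The question studied here is whether such extremal pairs exist among the subspaces of $L_p$.
For $p=1$ it asks whether two zonoids in $\R^n$ can be at distance of order $n$.
Recall that a zonoid is a Hausdorff limit of Minkowski sums of segments, and that a symmetric convex body is a zonoid exactly when its polar is the unit ball of a subspace of $L_1$.

All spaces are real.
For normed spaces $X,Y$ of the same finite dimension put
$$ \BM(X,Y)=\inf\bigl\{\|S\|_{X\to Y}\|S^{-1}\|_{Y\to X}:S\ \hbox{is a linear isomorphism}\bigr\}. $$
The distance between two symmetric convex bodies is that of the spaces having them as unit balls, and $\BM(X,Y)=\BM(X^*,Y^*)$.
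Let
$$ D_p(n):=\sup\{\BM(X,Y):X,Y\subset L_p,\ \dim X=\dim Y=n\}. $$
In the terminology of Huang and Tikhomirov~\cite{HuangTikhomirov26}, this quantity measures the local inhomogeneity of $L_p$.
Accounts of the Banach--Mazur distance can be found in~\cite{Tomczak89,LassakSzarek26}, and of the finite dimensional subspaces of $L_p$ in~\cite{JohnsonSchechtman01}.

Lewis~\cite{Lewis78} proved that $\BM(X,\ell_2^n)\ls n^{|1/p-1/2|}$ for every $n$ dimensional subspace $X$ of $L_p$.
Hence
\begin{equation}\label{eq:lewis} D_p(n)\ls n^{|2/p-1|}.\end{equation}
For $p\gr2$ this is the correct order.
Indeed, the duals of Gluskin's spaces are subspaces of $\ell_\infty^N$ with $N\ls Cn$, and the same two subspaces equipped with the $\ell_p$ norm are at distance at least $cnN^{-2/p}$.
By duality, the order in~\eqref{eq:lewis} is also attained by two quotients of $\ell_p^N$ when $p<2$.

For subspaces of $L_p$ with $p<2$ no bound of smaller order than~\eqref{eq:lewis} appears to have been known.
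Random rotations, which give many of the classical upper bounds~\cite{DMT81,BourgainMilman86}, do not help, because a typical rotation and its inverse have norms of order $n^{1/p-1/2}$ already on $\ell_p^n$.
The case in which one of the spaces is $\ell_1^n$ has recently been understood.
Friedland, Naor and Youssef~\cite{FNY26} proved that $\BM(\ell_1^n,Y)\ls2n^{2/3}$ for every $Y$, and Friedland~\cite{Friedland26} found spaces $Y$ with
\begin{equation}\label{eq:friedland} \BM(\ell_1^n,Y)\gr cn^{2/3}(\ln n)^{-5/6}.\end{equation}
For two subspaces of $L_1$, however, passing through $\ell_1^n$ gives only the order $n^{4/3}$.

The first theorem answers the question in the negative in the whole range $1\ls p<2$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for every $n$,
$$ D_1(n)\ls Cn^{2/3}. $$
If $1<p<2$ and $\alpha=1/p-1/2$, there is a constant $C_p$ such that, for every $n$,
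$$ D_p(n)\ls C_p\,n^{2\alpha-\alpha^2/5}. $$
\end{theorem}

The estimate for $p=1$ needs an assumption on only one of the two spaces.
It is a special case of a general inequality.
Let $c_1(X)$ be the infimum of $\BM(X,X_1)$ over all subspaces $X_1$ of $L_1$ with $\dim X_1=\dim X$.

\begin{theorem}\label{thm:radius}
There is an absolute constant $C$ such that, for all $n$ dimensional normed spaces $X$ and $Y$,
$$ \BM(X,Y)\ls Cn^{2/3}c_1(X)^{2/3}. $$
\end{theorem}

Theorem~\ref{thm:radius} and~\eqref{eq:friedland} show that the largest distance between a zonoid and a symmetric convex body in $\R^n$ is $n^{2/3}$ up to a factor $C(\ln n)^{5/6}$.
In particular the exponent of $n$ cannot be lowered.
Since $c_1(X)\ls\sqrt n$ for every $X$, Gluskin's theorem shows that the exponent of $c_1(X)$ cannot be lowered either.
The inequality also gives a necessary condition for a pair to be extremal.
If $\BM(X,Y)\gr\delta n$, then each of $X,Y,X^*,Y^*$ requires distortion at least $c\delta^{3/2}\sqrt n$ in $L_1$.
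The exact order of $D_p(n)$ for $p<2$ is not determined here.

\medskip
\noindent \textbf{Relation to earlier methods.}
The closest earlier work is~\cite{FNY26}, which is the case $X=\ell_1^n$ of Theorem~\ref{thm:radius}.
Two devices used below come from that paper.
One is the maximization of a regularized determinant, with the exchange of a single vector.
The other is the completion of an operator by polar decomposition.
In~\cite{FNY26} the cost of the completion is estimated on the $n$ basis vectors of $\ell_1^n$.
Lemma~\ref{lem:loewner} replaces this step by an estimate that holds for an arbitrary domain, and this is what produces the optimal power of $c_1(X)$.
The exchange argument relies on the fact that the columns of a contraction on $\ell_1^N$ can be changed independently of each other.
This fails for $p>1$, where a different, random construction is used.
It divides the coordinates into blocks of an intermediate size, an idea familiar from the study of distances between symmetric spaces~\cite{Tomczak83}.
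Its analysis uses a theorem of Bandeira, Boedihardjo and van Handel~\cite{BBvH23}.

Both proofs follow the same plan.
The space $X$ is placed in $\ell_p^N$, with $N$ nearly proportional to $n$, and the coordinate vectors of $\ell_p^N$ are sent to suitable vectors of $Y$.
This gives an operator $T:X\to Y$ of small norm which may be almost singular in some directions.
These directions are then repaired by an operator that factors through a Euclidean space.
For $p=1$, let $k$ be the effective number of almost singular directions and put $\kappa=c_1(X)$.
With a regularization parameter $\theta$, the distance is at most of order $\kappa\sqrt{k/\theta}+k$, and the exchange argument gives $k\ls N\sqrt\theta$.
For $p>1$ the vectors of $Y$ are Gaussian, and each is drawn from one or two of $m$ blocks.
The type $p$ inequality gains a factor $m^\alpha$ over a random rotation.
The singular values below a level $\eta$ are then raised to that level, which leads to the bound $n^{2\alpha}(m^{-\alpha}\eta^{-1}+\eta^{1/2})$ up to logarithms.
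The final choices are
$$ \theta\approx(\kappa^2/N)^{2/3},\qquad m\approx n^{2\alpha/3},\qquad \eta=m^{-2\alpha/3}. $$

\noindent \textbf{Organization of the paper.}
The notation and the reduction to subspaces of $\ell_p^N$ are in Section~2.
The completion lemmas and the determinant estimate are in Section~3.
The Gaussian operator is constructed and analyzed in Section~4.
Both theorems are deduced in Section~5.

\section{Reduction and notation}

Every $n$ dimensional space $Y$ is identified with $\R^n$, and $B_Y$ is its unit ball.
The standard inner product is $\langle\cdot,\cdot\rangle$ and the corresponding norm is $|\cdot|$.
For a matrix $T$, the symbols $T^*$, $\|T\|$ and $\|T\|_{\HS}$ stand for the transpose, the Euclidean operator norm and the Hilbert--Schmidt norm.
The identity is $I$, the orthogonal projection onto a subspace $F$ is $\Pi_F$, and $(x\otimes y)z=\langle z,y\rangle x$.
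The positive semidefinite order is written $\preceq$.
The letters $c,C$ are reserved for positive absolute constants, and $C_p$ for constants depending only on $p$; they need not be the same at each occurrence.

For $M\succeq0$ and $A\succ0$ put
$$ w_Y(M):=\max_{f\in B_{Y^*}}\langle Mf,f\rangle^{1/2},\qquad \rho_Y(A):=\max_{y\in B_Y}|A^{-1/2}y|. $$
The function $\rho_Y$ is decreasing, while $w_Y^2$ is increasing, subadditive and positively homogeneous.
For every matrix $V$ with $n$ rows,
\begin{equation}\label{eq:wV} w_Y(VV^*)=\|V\|_{\ell_2\to Y}.\end{equation}
In particular $w_Y\ls1$ on the compact convex set
$$ \mathcal M_Y:=\conv\{y\otimes y:y\in B_Y\}. $$

Suppose that $Y\subset L_p$, where $1\ls p<2$.
Independent symmetric random vectors $\xi_j$ in $Y$ satisfy
\begin{equation}\label{eq:type} \E\Bigl\|\sum_j\xi_j\Bigr\|_Y^p\ls\sum_j\E\|\xi_j\|_Y^p.\end{equation}
This follows by integrating the scalar inequalities $\E|\sum_j\xi_j|^p\ls\E(\sum_j\xi_j^2)^{p/2}\ls\sum_j\E|\xi_j|^p$.
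With $g$ a standard Gaussian vector in $\R^n$, put
$$ \ell_Y(M):=\bigl(\E\|M^{1/2}g\|_Y^p\bigr)^{1/p}. $$
Then $\ell_Y^p$ is subadditive by~\eqref{eq:type} and increasing by Jensen's inequality.
Moreover $\ell_Y(tM)=\sqrt t\,\ell_Y(M)$ and $\ell_Y(y\otimes y)\ls\|y\|_Y$.
For an invertible $S$, none of $w_Y,\rho_Y,\ell_Y$ changes when $B_Y$ is replaced by $SB_Y$ and the argument $M$ by $SMS^*$.

The following embedding theorems are needed.
For $n\gr2$, every $n$ dimensional subspace of $L_p$ is at distance at most $2$ from a subspace of $\ell_p^N$, where
\begin{equation}\label{eq:embedding} N\ls Cn\quad\hbox{if }p=1,\qquad N\ls C_pn(\ln n)^3\quad\hbox{if }1<p<2.\end{equation}
The first bound is due to Reis and Rothvoss~\cite[Theorem~3]{ReisRothvoss26}.
Talagrand's earlier bound $N\ls Cn\ln n$~\cite{Talagrand90} would give Theorem~\ref{thm:radius} with an extra factor $(\ln n)^{2/3}$.
The second bound is due to Bourgain, Lindenstrauss and Milman~\cite{BLM89}.
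Its logarithmic factor, recently removed by Dai and Kosov~\cite{DaiKosov26}, is harmless here.

\section{The determinant estimate}

The first lemma turns a possibly singular operator into an isomorphism.
The construction by polar decomposition is that of~\cite[Section~2]{FNY26}; the error is recorded in a form that applies to any domain.

\begin{lemma}\label{lem:completion}
Let $X,Y$ be $n$ dimensional normed spaces and let $T$ be an $n\times n$ matrix.
Let $W\succ0$ and $P\succeq0$, suppose that $A:=TWT^*+P$ is invertible, and put $Q:=W^{-1}-T^*A^{-1}T$.
Then $Q\succeq0$, $\tr(QW)=\tr(A^{-1}P)$ and
$$ \BM(X,Y)\ls w_X(W)\,\rho_Y(A)\Bigl(\|T\|_{X\to Y}+w_Y(P)\max_{x\in B_X}\langle Qx,x\rangle^{1/2}\Bigr). $$
\end{lemma}

\begin{proof}
The substitution $x=W^{1/2}x'$ in $X$ replaces $T$, $W$ and $Q$ by $TW^{1/2}$, $I$ and $W^{1/2}QW^{1/2}$, and leaves the assertions unchanged.
Assume therefore that $W=I$.

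Write $A^{-1/2}T=U\Theta$ with $U$ orthogonal and $\Theta\succeq0$.
Then $Q=I-\Theta^2$ and
$$ UQU^*=I-A^{-1/2}TT^*A^{-1/2}=A^{-1/2}PA^{-1/2}. $$
This gives the first two assertions.
It also shows that $V:=A^{1/2}UQ^{1/2}$ satisfies $VV^*=P$.
Put $S:=A^{1/2}U$.
Since $T=A^{1/2}U\Theta$,
$$ S-T=A^{1/2}U(I-\Theta)=V(I+\Theta)^{-1}Q^{1/2}. $$
By~\eqref{eq:wV} and $\|(I+\Theta)^{-1}\|\ls1$, it follows that $\|Sx\|_Y\ls\|Tx\|_Y+w_Y(P)|Q^{1/2}x|$ for every $x$.
In the other direction,
$$ \|S^{-1}y\|_X\ls w_X(I)\,|U^*A^{-1/2}y|\ls w_X(I)\,\rho_Y(A)\,\|y\|_Y. $$
The product of the two bounds is the required estimate.
\end{proof}

The quadratic form $Q$ measures the part of a vector that lies in the almost singular directions of $T$.
The next lemma chooses $W$ so that this form is bounded on all of $B_X$ by the effective number of such directions.
For $T=0$ the extremal problem in the proof is a regularized form of the Kiefer--Wolfowitz description of the L\"owner ellipsoid~\cite{KieferWolfowitz60}.

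\begin{lemma}\label{lem:loewner}
Let $X,Y$ be $n$ dimensional normed spaces with $\|x\|_X\ls|x|$ for all $x$.
Let $T$ be an $n\times n$ matrix and let $P\succeq0$.
Suppose that $A:=TT^*+P$ is invertible and put $k:=\tr(A^{-1}P)$.
Then
$$ \BM(X,Y)\ls\sqrt2\,\rho_Y(A)\bigl(\|T\|_{X\to Y}+w_Y(P)\sqrt k\bigr). $$
\end{lemma}

\begin{proof}
For $W\in I+\mathcal M_X$ put $A_W:=TWT^*+P$, and note that $A_W\succeq A$.
Let $W=I+W'$, with $W'\in\mathcal M_X$, be a point of $I+\mathcal M_X$ at which
$$ \Phi(W):=\ln\det A_W-\ln\det W $$
is minimal.
The gradient of $\Phi$ at $W$ is $-Q$, where $Q=W^{-1}-T^*A_W^{-1}T$.
For $x\in B_X$ the derivative of $\Phi$ in the direction $x\otimes x-W'$ is nonnegative.
Together with the first two assertions of Lemma~\ref{lem:completion}, this gives
$$ \langle Qx,x\rangle\ls\tr(QW')\ls\tr(QW)=\tr(A_W^{-1}P)\ls k. $$
Moreover $w_X(W)^2\ls w_X(I)^2+w_X(W')^2\ls2$ and $\rho_Y(A_W)\ls\rho_Y(A)$.
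The distance estimate of Lemma~\ref{lem:completion} now applies.
\end{proof}

It remains to find an operator for which $k$ and $\rho_Y(A)$ are both small.
This is done by the exchange argument of~\cite[Section~3]{FNY26}, applied to a redundant system of functionals in place of a basis.

\begin{proposition}\label{prop:det}
Let $X,Y$ be $n$ dimensional normed spaces and suppose that $u_1,\ldots,u_N\in\R^n$ satisfy
$$ \|x\|_X\ls\sum_{j=1}^N|\langle x,u_j\rangle|\ls\kappa\|x\|_X\qquad(x\in\R^n). $$
Then, for every $\theta>0$,
$$ \BM(X,Y)\ls\sqrt2\bigl(\kappa N^{1/2}\theta^{-1/4}+N\theta^{1/2}\bigr). $$
\end{proposition}

\begin{proof}
Choose the coordinates in $X$ so that $\sum_ju_j\otimes u_j=I/N$.
The Cauchy--Schwarz inequality then gives $\|x\|_X\ls|x|$.
Consider all pairs
$$ T=\sum_{j=1}^Nz_j\otimes u_j\quad(z_1,\ldots,z_N\in B_Y),\qquad M\in\mathcal M_Y. $$
Every such $T$ satisfies $\|T\|_{X\to Y}\ls\kappa$.
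Fix a pair for which the determinant of $A:=TT^*+\theta M$ is maximal.
The maximum is positive because $\mathcal M_Y$ contains an invertible matrix.
Put
$$ \rho:=\rho_Y(A),\qquad k:=\theta\tr(A^{-1}M),\qquad Q:=I-T^*A^{-1}T. $$
By Lemma~\ref{lem:completion}, $Q\succeq0$ and $\tr Q=k$.

Varying $M$ towards $y\otimes y$ shows that $\langle A^{-1}y,y\rangle\ls\tr(A^{-1}M)$ for every $y\in B_Y$.
Conversely, $\tr(A^{-1}M)\ls\rho^2$ because $M\in\mathcal M_Y$.
Thus
\begin{equation}\label{eq:rho} \rho^2=k/\theta.\end{equation}

Next, $T$ is varied.
Replacing $T$ by $T+v\otimes u$ changes $A$ into
$$ A'=A+|u|^2v\otimes v+v\otimes Tu+Tu\otimes v. $$
Write $\omega=\langle A^{-1}v,v\rangle$, $\beta=\langle A^{-1}v,Tu\rangle$ and $\gamma=\langle A^{-1}Tu,Tu\rangle$.
Sylvester's determinant identity gives
\begin{equation}\label{eq:exchange}
\frac{\det A'}{\det A}=\det\begin{pmatrix}1+\beta+|u|^2\omega&|u|^2\beta+\gamma\\ \omega&1+\beta\end{pmatrix}=(1+\beta)^2+\omega\langle Qu,u\rangle.
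\end{equation}
Take $y\in B_Y$ with $|A^{-1/2}y|=\rho$ and fix $j$.
For one of the two signs, the vector $v=\pm y-z_j$ satisfies $|A^{-1/2}v|\gr\rho$.
The operator $T+v\otimes u_j$ is admissible, since it is obtained by putting $\pm y$ in the place of $z_j$.
Maximality and~\eqref{eq:exchange} therefore give $\rho^2\langle Qu_j,u_j\rangle\ls1$.
The sum of these inequalities over $j$ reads $\rho^2k/N\ls N$.
In view of~\eqref{eq:rho},
\begin{equation}\label{eq:k} k\ls N\sqrt\theta.\end{equation}

Apply Lemma~\ref{lem:loewner} with $P=\theta M$.
Since $w_Y(P)\ls\sqrt\theta$,
$$ \BM(X,Y)\ls\sqrt2\,\rho\bigl(\kappa+\sqrt{\theta k}\bigr)=\sqrt2\bigl(\kappa\sqrt{k/\theta}+k\bigr), $$
and~\eqref{eq:k} finishes the proof.
\end{proof}

\section{Gaussian blocks and the resolvent estimate}

In this section $1\ls p<2$ and $\alpha=1/p-1/2$.
An integer $1\ls m\ls n/4$ is fixed, and
$$ b:=n/m,\qquad R:=n^\alpha,\qquad L:=m^\alpha. $$
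Thus $b\gr4$ and $R/L=b^\alpha$.

The first lemma splits a suitable Euclidean structure on a subspace of $L_p$ into $m$ covariance matrices.
Each of them behaves on average like a sum over $b$ coordinates of $\ell_p^n$.
The selection of $2n$ vectors at the start of the proof is the determinant construction of a volumetric spanner; see~\cite{BMV23}.

\begin{lemma}\label{lem:blocks}
Let $Y$ be an $n$ dimensional subspace of $L_p$.
In suitable coordinates on $Y$ there are matrices $M_1,\ldots,M_m\succeq0$ and $P\succ0$ such that
\begin{equation}\label{eq:blocks} \sum_{i=1}^mM_i=I,\qquad \tr M_i\gr b/4,\qquad \ell_Y(M_i)^p\ls4b,\qquad w_Y(M_i)\ls5RL\end{equation}
for every $i$, and
\begin{equation}\label{eq:P} P\preceq I,\qquad w_Y(P)\ls R,\qquad \rho_Y(P)\ls\sqrt2.\end{equation}
\end{lemma}

\begin{proof}
Choose $y_1,\ldots,y_{2n}\in B_Y$ maximizing $\det(\sum_jy_j\otimes y_j)$, and take coordinates in which $\sum_jy_j\otimes y_j=I$.
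Some $j$ satisfies $|y_j|^2\ls1/2$.
Replacing this $y_j$ by $y\in B_Y$ multiplies the determinant by $(1-|y_j|^2)(1+|y|^2)+\langle y,y_j\rangle^2$.
This factor is at most one, so $|y|\ls1$ for every $y\in B_Y$.

By Lewis's theorem there is $\Lambda\succ0$ with $\|y\|_Y\ls|\Lambda y|\ls R\|y\|_Y$ for all $y$.
Put $P_0:=(I+R^{-2}\Lambda^2)^{-1}$.
Then $\Lambda P_0\Lambda\preceq R^2I$, and $\langle P_0^{-1}y,y\rangle=|y|^2+R^{-2}|\Lambda y|^2\ls2$ on $B_Y$.
Hence
\begin{equation}\label{eq:P0} P_0\preceq I,\qquad w_Y(P_0)\ls R,\qquad \rho_Y(P_0)\ls\sqrt2.\end{equation}

Arrange the $y_j$ in order of decreasing Euclidean length and distribute them cyclically into $m$ classes.
Each class has at most $3b$ members.
The sums of $|y_j|^2$ over two classes differ by at most one, and their average is $b$, so each sum is at least $b-1$.
Let $V_i$ be the matrix whose columns are the vectors of the $i$th class.
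Then
$$ \sum_{i=1}^mV_iV_i^*=I,\qquad \|V_i\|\ls1,\qquad \|V_i\|_{\HS}^2\gr b-1,\qquad \|\Lambda V_i\|_{\HS}^2\ls3bR^2. $$
At most $b/(4L^2)$ singular values of $\Lambda V_i$ exceed $4RL$.
Let $\Pi_i$ be the orthogonal projection whose kernel is spanned by the corresponding right singular vectors, and put $\Sigma_i:=V_i\Pi_iV_i^*$.
Since $\Sigma_i\preceq V_iV_i^*$,
\begin{equation}\label{eq:Sigmai} \tr\Sigma_i\gr b-1-\frac b4\gr\frac b2,\qquad \ell_Y(\Sigma_i)^p\ls3b,\qquad w_Y(\Sigma_i)\ls\|\Lambda V_i\Pi_i\|\ls4RL.\end{equation}

The directions lost in this truncation are now restored.
The matrix $\Delta:=I-\sum_{i=1}^m\Sigma_i$ satisfies $0\preceq\Delta\preceq I$ and $\rank\Delta\ls n/(4L^2)$.
Put
$$ F:=\ker\Delta,\qquad F':=P_0^{-1/2}F,\qquad \Sigma_0:=P_0^{1/2}(I-\Pi_{F'})P_0^{1/2}. $$
The matrix $P_0-\Sigma_0=P_0^{1/2}\Pi_{F'}P_0^{1/2}$ has its range in $F$ and is at most $I$.
Consequently $P_0-\Sigma_0\preceq\Pi_F\preceq I-\Delta$, and therefore
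\begin{equation}\label{eq:Sigma} P_0\preceq\Sigma:=\Sigma_0+\sum_{i=1}^m\Sigma_i\preceq2I.\end{equation}
Since $\Sigma_0\preceq P_0$, one has $w_Y(\Sigma_0)\ls R$ and $\Lambda\Sigma_0\Lambda\preceq R^2I$.
Also $\rank\Sigma_0\ls n/(4L^2)$, so
\begin{equation}\label{eq:Sigma0} \ell_Y(\Sigma_0/m)\ls\bigl(\tr(\Lambda\Sigma_0\Lambda)/m\bigr)^{1/2}\ls\frac{R\sqrt b}{2L}\ls b^{1/p}.\end{equation}

The matrices $M_i':=\Sigma_i+\Sigma_0/m$, $1\ls i\ls m$, have sum $\Sigma$.
By~\eqref{eq:Sigmai}--\eqref{eq:Sigma0},
$$ \tr(\Sigma^{-1}M_i')\gr b/4,\qquad \ell_Y(M_i')^p\ls4b,\qquad w_Y(M_i')^2\ls17R^2L^2. $$
Finally change coordinates by $\Sigma^{-1/2}$, and put $M_i:=\Sigma^{-1/2}M_i'\Sigma^{-1/2}$ and $P:=\Sigma^{-1/2}P_0\Sigma^{-1/2}$.
The last display becomes~\eqref{eq:blocks}, while~\eqref{eq:P} follows from~\eqref{eq:P0} and~\eqref{eq:Sigma}.
\end{proof}

The next lemma says that, on average, a fixed vector has only a fraction of order $\eta$ of its squared length in the singular directions below level $\eta$.
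It rests on the following case of~\cite[Theorem~2.8]{BBvH23}.
Let $H=\sum_t\gamma_tH_t$, where the $H_t$ are real symmetric matrices and the $\gamma_t$ are independent standard Gaussian variables.
Let $H_{\mathrm{free}}$ be the matrix obtained by replacing the $\gamma_t$ with a free semicircular family in a noncommutative probability space with trace $\tau$.
Put
$$ \sigma(H)^2:=\|\E H^2\|,\qquad v(H)^2:=\sup_{\|B\|_{\HS}\ls1}\E\bigl(\tr(HB)\bigr)^2. $$
Then, for every $\eta>0$,
\begin{equation}\label{eq:BBvH} \bigl\|\E(\iu\eta-H)^{-1}-(\mathrm{id}\otimes\tau)\bigl[(\iu\eta-H_{\mathrm{free}})^{-1}\bigr]\bigr\|\ls\sigma(H)^2v(H)^2\eta^{-5}.\end{equation}

\begin{lemma}\label{lem:resolvent}
Let $u_1,\ldots,u_N\in\R^n$, and let $\xi_1,\ldots,\xi_N$ be independent centered Gaussian vectors in $\R^n$ with covariance matrices $\Gamma_1,\ldots,\Gamma_N$.
Suppose that
\begin{equation}\label{eq:balanced} \sum_ju_j\otimes u_j=I,\qquad \sum_j|u_j|^2\Gamma_j=I,\qquad \tr\Gamma_j=1,\qquad \Gamma_j\preceq\frac4bI.\end{equation}
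Then $T:=\sum_j\xi_j\otimes u_j$ satisfies, for every $\eta>0$,
$$ \E\,\eta^2(T^*T+\eta^2I)^{-1}\preceq\eta\Bigl(1+\frac8{b\eta^5}\Bigr)I. $$
\end{lemma}

\begin{proof}
Apply~\eqref{eq:BBvH} to
\begin{equation}\label{eq:H} H=\begin{pmatrix}0&T\\T^*&0\end{pmatrix}.\end{equation}
By independence, $\E TT^*=\sum_j|u_j|^2\Gamma_j=I$ and $\E T^*T=\sum_j(\tr\Gamma_j)u_j\otimes u_j=I$.
Thus $\sum_tH_t^2=\E H^2=I$.
If $\|B\|_{\HS}\ls1$ and $B_{12},B_{21}$ are the off diagonal blocks of $B$, then $B':=B_{12}+B_{21}^*$ satisfies $\|B'\|_{\HS}^2\ls2$ and $\tr(HB)=\sum_j\langle\xi_j,B'u_j\rangle$.
The variance of this sum is at most $(4/b)\sum_j|B'u_j|^2\ls8/b$.
Hence $v(H)^2\ls8/b$.

The matrix $(\mathrm{id}\otimes\tau)[H_{\mathrm{free}}^r]$ is a sum over the noncrossing pairings of $\{1,\ldots,r\}$.
The term of a pairing is the sum of $H_{t_1}\cdots H_{t_r}$ over all indices that agree on its pairs.
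Every noncrossing pairing contains a pair of neighbors, which can be removed because $\sum_tH_t^2=I$.
By induction each term equals $I$.
It follows that $(\mathrm{id}\otimes\tau)[f(H_{\mathrm{free}})]=(\int f\,d\mu)I$ for every polynomial $f$, where $\mu$ is the standard semicircle law.
By uniform approximation the same holds for continuous $f$.
Since
$$ \Bigl|\int\frac{d\mu(t)}{\iu\eta-t}\Bigr|=\frac{\sqrt{\eta^2+4}-\eta}2\ls1, $$
inequality~\eqref{eq:BBvH} gives $\|\E(\iu\eta-H)^{-1}\|\ls1+8/(b\eta^5)$.
The imaginary part of $(\iu\eta-H)^{-1}$ is $-\eta(H^2+\eta^2I)^{-1}$, and its lower right block is $-\eta(T^*T+\eta^2I)^{-1}$.
The lemma follows.
\end{proof}

Estimates for a fixed vector are made uniform on the unit ball of $\ell_p^N$ by a standard reduction to sign vectors.
Let $\mathcal S_s$ be the set of vectors in $\{-1,0,1\}^N$ with exactly $s$ nonzero coordinates.

\begin{lemma}\label{lem:signs}
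Let $\varphi$ be a seminorm on $\R^N$.
\begin{enumerate}
\item[\rm(i)] If $\varphi(e)\ls Ks^{1/p}$ for all $1\ls s\ls N$ and $e\in\mathcal S_s$, then $\varphi(a)\ls K(1+\ln N)\|a\|_p$ for all $a\in\R^N$.
\item[\rm(ii)] Suppose that $\varphi$ depends on a standard Gaussian vector, and that $\varphi(e)$ is a $\lambda\sqrt s$-Lipschitz function of that vector whenever $e\in\mathcal S_s$.
Then, with probability at least $1-1/N$,
$$ \varphi(e)\ls\E\varphi(e)+2\lambda s\sqrt{\ln(2N)}\qquad\hbox{for all }1\ls s\ls N\hbox{ and }e\in\mathcal S_s. $$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\|a\|_p=1$, let $a_1^*\gr\cdots\gr a_N^*$ be the absolute values of the coordinates of $a$, and put $a_{N+1}^*=0$.
Then $a=\sum_s(a_s^*-a_{s+1}^*)e^{(s)}$ for suitable $e^{(s)}\in\mathcal S_s$.
Since $a_s^*\ls s^{-1/p}$ and $s^{1/p}-(s-1)^{1/p}\ls s^{1/p-1}$, summation by parts gives
$$ \varphi(a)\ls K\sum_{s=1}^Na_s^*\bigl(s^{1/p}-(s-1)^{1/p}\bigr)\ls K\sum_{s=1}^N\frac1s. $$
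This proves~(i).
By Gaussian concentration, the inequality in~(ii) fails for a fixed $e\in\mathcal S_s$ with probability at most $(2N)^{-2s}$.
As $|\mathcal S_s|\ls(2N)^s$, the total probability of failure is at most $\sum_{s\gr1}(2N)^{-s}\ls1/N$.
\end{proof}

\begin{proposition}\label{prop:gauss}
Let $X\subset\ell_p^N$ and $Y\subset L_p$ be $n$ dimensional subspaces.
Let $0<\eta\ls1$ and suppose that
\begin{equation}\label{eq:conditions} m^{1/2+2\alpha}\ls n^\alpha,\qquad b\eta^5\gr1,\qquad b\eta^{3+1/(2\alpha)}\gr1.\end{equation}
Then
$$ \BM(X,Y)\ls C\Bigl(\frac Nn\Bigr)^{1/2}\bigl(\ln(2N)\bigr)^{3/2}\,n^{2\alpha}\Bigl(\frac1{m^\alpha\eta}+\sqrt\eta\Bigr). $$
\end{proposition}

\begin{proof}
Identify $X$ with $\R^n$ by means of a basis that is orthonormal in $\R^N$.
There are then vectors $u_1,\ldots,u_N$ with
$$ \sum_ju_j\otimes u_j=I,\qquad \|x\|_X=\|Jx\|_p,\qquad\hbox{where }Jx:=(\langle x,u_j\rangle)_{j\ls N}. $$
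Coordinates that vanish on $X$ may be discarded, so assume $u_j\ne0$.
Note that $|u_j|\ls1$ and $\sum_j|u_j|^2=n$, and that $w_X(I)\ls N^\alpha$ by H\"older's inequality.
On $Y$ use the coordinates and the matrices $M_i,P$ of Lemma~\ref{lem:blocks}, and put $b_i:=\tr M_i$.
Then $b_i\gr b/4\gr1$ and $\sum_ib_i=n$.

The coordinates of $X$ are matched with the blocks as follows.
Divide $[0,n]$ once into consecutive intervals of lengths $|u_1|^2,\ldots,|u_N|^2$, and once into consecutive intervals of lengths $b_1,\ldots,b_m$.
Let $t_{ij}$ be the proportion of the $j$th interval of the first division that lies in the $i$th interval of the second.
Then $\sum_it_{ij}=1$ and $\sum_jt_{ij}|u_j|^2=b_i$, and for each $j$ at most two of the numbers $t_{ij}$ are nonzero.
The matrices
$$ \Gamma_j:=\sum_{i=1}^m\frac{t_{ij}}{b_i}M_i $$
satisfy~\eqref{eq:balanced}.
By~\eqref{eq:blocks} and the subadditivity of $\ell_Y^p$ and $w_Y^2$,
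\begin{equation}\label{eq:columns} \ell_Y(\Gamma_j)\ls\frac2{\sqrt b}(8b)^{1/p}\ls16b^\alpha,\qquad w_Y(\Gamma_j)\ls\frac{10RL}{\sqrt b}.\end{equation}
Let $g=(g_1,\ldots,g_N)$ be a standard Gaussian vector in $(\R^n)^N$ and put
$$ \xi_j:=\Gamma_j^{1/2}g_j,\qquad T:=\sum_j\xi_j\otimes u_j,\qquad Q_0:=\eta^2(T^*T+\eta^2I)^{-1}. $$
Define two random seminorms on $\R^N$ by
$$ \varphi_1(a):=\Bigl\|\sum_ja_j\xi_j\Bigr\|_Y,\qquad \varphi_2(a):=|Q_0^{1/2}J^*a|. $$
Since $J^*J=I$, one has $\varphi_1(Jx)=\|Tx\|_Y$ and $\varphi_2(Jx)=\langle Q_0x,x\rangle^{1/2}$.

Fix $e\in\mathcal S_s$.
By~\eqref{eq:type} and~\eqref{eq:columns}, $\E\varphi_1(e)\ls16b^\alpha s^{1/p}$.
By~\eqref{eq:columns} and the Cauchy--Schwarz inequality, $\varphi_1(e)$ is a Lipschitz function of $g$ with constant $10RL\sqrt{s/b}$.
Since $|J^*e|\ls\sqrt s$, Lemma~\ref{lem:resolvent} and the second condition in~\eqref{eq:conditions} give $\E\varphi_2(e)\ls3\sqrt{\eta s}$.
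With $H$ as in~\eqref{eq:H},
$$ \varphi_2(e)=\eta\,\bigl|(\iu\eta-H)^{-1}(0,J^*e)\bigr|. $$
If $T'$ and $H'$ correspond to another point $g'$, the resolvent identity and $\Gamma_j\preceq(4/b)I$ give
$$ \|(\iu\eta-H)^{-1}-(\iu\eta-H')^{-1}\|\ls\eta^{-2}\|T-T'\|\ls2\eta^{-2}b^{-1/2}|g-g'|. $$
Thus $\varphi_2(e)$ is a Lipschitz function of $g$ with constant $2\eta^{-1}\sqrt{s/b}$.

Put $h:=\ln(2N)$.
Since $N\gr n\gr4$, Lemma~\ref{lem:signs}(ii) provides a realization of $g$ such that, for all $s$ and all $e\in\mathcal S_s$,
\begin{equation}\label{eq:realization}
\varphi_1(e)\ls16b^\alpha s^{1/p}+\frac{20RL}{\sqrt b}\,s\sqrt h,\qquad
\varphi_2(e)\ls\sqrt{\eta s}\,\Bigl(3+4\sqrt{\frac{sh}{b\eta^3}}\Bigr).
\end{equation}
Fix this realization.
One has $s\ls s^{1/p}N^{1/2-\alpha}$, and the first condition in~\eqref{eq:conditions} gives
$$ \frac{RL}{\sqrt b}N^{1/2-\alpha}=m^{1/2+\alpha}\Bigl(\frac Nn\Bigr)^{1/2-\alpha}\ls b^\alpha\Bigl(\frac Nn\Bigr)^{1/2-\alpha}. $$
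Lemma~\ref{lem:signs}(i) therefore yields
\begin{equation}\label{eq:Tnorm} \|T\|_{X\to Y}\ls Ch^{3/2}\Bigl(\frac Nn\Bigr)^{1/2-\alpha}b^\alpha.\end{equation}
If $s\ls\eta^{-1/(2\alpha)}$, then $s\ls b\eta^3$ by the third condition in~\eqref{eq:conditions}, and~\eqref{eq:realization} gives $\varphi_2(e)\ls7\sqrt{\eta h}\,s^{1/p}$.
If $s>\eta^{-1/(2\alpha)}$, then $Q_0\preceq I$ gives $\varphi_2(e)\ls\sqrt s=s^{-\alpha}s^{1/p}\ls\sqrt\eta\,s^{1/p}$.
A second application of Lemma~\ref{lem:signs}(i) shows that
\begin{equation}\label{eq:Qnorm} \max_{x\in B_X}\langle Q_0x,x\rangle^{1/2}\ls Ch^{3/2}\sqrt\eta.\end{equation}

Now apply Lemma~\ref{lem:completion} with $W=I$ and with $\eta^2P$ in the place of $P$.
By~\eqref{eq:P}, the matrix $A=TT^*+\eta^2P$ satisfies $\eta^2P\preceq A\preceq TT^*+\eta^2I$.
Hence
$$ \rho_Y(A)\ls\frac{\sqrt2}\eta,\qquad w_Y(\eta^2P)\ls\eta R,\qquad Q\preceq I-T^*(TT^*+\eta^2I)^{-1}T=Q_0. $$
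Together with~\eqref{eq:Tnorm} and~\eqref{eq:Qnorm}, these bounds give
$$ \BM(X,Y)\ls Ch^{3/2}\,\frac{N^\alpha}\eta\Bigl(\Bigl(\frac Nn\Bigr)^{1/2-\alpha}b^\alpha+R\eta^{3/2}\Bigr). $$
Since $b^\alpha=n^\alpha m^{-\alpha}$, $R=n^\alpha$ and $\alpha\ls1/2$, this implies the stated estimate.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:radius}]
Assume $n\gr2$.
By~\eqref{eq:embedding}, the space $X$ satisfies the hypothesis of Proposition~\ref{prop:det} with $N\ls Cn$ and $\kappa\ls3c_1(X)$.
For $\theta=(\kappa^2/N)^{2/3}$ both terms in that proposition equal $(N\kappa)^{2/3}$.
Hence
$$ \BM(X,Y)\ls2\sqrt2\,(N\kappa)^{2/3}\ls Cn^{2/3}c_1(X)^{2/3}, $$
as claimed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first assertion is the case $c_1(X)=1$ of Theorem~\ref{thm:radius}.
Let $1<p<2$, and let $X,Y$ be $n$ dimensional subspaces of $L_p$.
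By enlarging $C_p$ it may be assumed that $n\gr8$.
At the cost of a factor $2$, replace $X$ by a subspace of $\ell_p^N$ with $N\ls C_pn(\ln n)^3$.
Choose
$$ m=\lfloor n^{2\alpha/3}\rfloor,\qquad \eta=m^{-2\alpha/3}. $$
Since $\alpha<1/2$, one has $1\ls m\ls n^{1/3}\ls n/4$.
The three conditions in~\eqref{eq:conditions} hold, because
$$ m^{1/2+2\alpha}\ls m^{3/2}\ls n^\alpha,\qquad b\eta^5=\frac n{m^{1+10\alpha/3}}\gr\frac n{m^3}\gr1,\qquad b\eta^{3+1/(2\alpha)}=\frac n{m^{4/3+2\alpha}}\gr\frac n{m^3}\gr1. $$
Moreover $m\gr n^{2\alpha/3}/2$, so
$$ \frac1{m^\alpha\eta}=\sqrt\eta=m^{-\alpha/3}\ls2n^{-2\alpha^2/9}. $$
Proposition~\ref{prop:gauss} now gives
$$ \BM(X,Y)\ls C_p(\ln n)^3\,n^{2\alpha-2\alpha^2/9}. $$
As $2/9>1/5$, the right hand side is at most $C_pn^{2\alpha-\alpha^2/5}$ after another change of $C_p$.
\end{proof}

The quadratic dependence of the saving on $\alpha$ comes from the first condition in~\eqref{eq:conditions}.
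That condition forces $m\ls n^{2\alpha/(1+4\alpha)}$, while $m^{-\alpha}\eta^{-1}+\eta^{1/2}\gr m^{-\alpha/3}$ for every $\eta$.
Proposition~\ref{prop:gauss} can therefore lower the exponent in~\eqref{eq:lewis} by at most $2\alpha^2/(3+12\alpha)$.
For $p$ close to $1$ the first assertion of Theorem~\ref{thm:main} gives more, since $L_p$ embeds isometrically into $L_1$ and so $D_p(n)\ls Cn^{2/3}$.
The exponent $2/3$ is optimal for the distance between a zonoid and an arbitrary symmetric convex body.
Whether it is optimal when both bodies are zonoids is left open.

\bigskip

\footnotesize
\bigskip

\noindent {\bf Keywords:} Banach--Mazur distance; Zonoids; Subspaces of $L_p$; Determinant maximization; Gaussian random matrices.

\noindent {\bf 2020 MSC:} Primary 46B07; Secondary 52A21, 52A23, 60B20.

\end{document}
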